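\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Uniformization of Planar Coulomb Systems]{Uniformization of Planar Coulomb Systems and the Mean-Field Limit Uniform in Planck's Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum particles in the plane, interacting through the Coulomb potential of either sign without any cutoff, are considered in the mean-field scaling. It is proved that smooth factorized mixed states follow the Hartree equation in trace norm, with an error that is a negative power of the particle number $N$ and is uniform for all small values of Planck's constant $\hbar$. The planar Vlasov--Poisson equation is thereby derived from the Schr\"odinger equation, on every finite time interval and with no relation between $N$ and $\hbar$. The same is proved for the potentials $\pm|x|^{-\lambda}$, $0<\lambda<1/2$, in three dimensions, as long as the Vlasov solution is smooth. The method is to second-quantize the equation for the square root of the density operator. This gives a linear ultrahyperbolic equation for bosons, whose approximate solution is constructed with bounds independent of $\hbar$.
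\end{abstract}

\maketitle

\section{Introduction}

The passage from the Schr\"odinger equation for $N$ particles to the Vlasov equation involves two limits, $N\to\infty$ and $\hbar\to0$. For smooth potentials it was carried out in \cite{NS,Sp} with $\hbar$ tied to $N$. The two limits were later shown to be independent of each other \cite{GMaP}, and for Lipschitz forces there are estimates uniform as $\hbar\to0$ \cite{GMP}.

Much less is known for singular forces. For the Coulomb potential, Golse and Paul \cite{GP} treated the joint limit when the limiting distribution is monokinetic. For distributions with a spread of velocities, the closest result known to us is that of Chong, Lafleche and Saffirio \cite{CLS}. They derive the Vlasov equation from mixed fermionic states for $|x|^{-\lambda}$, $\lambda<1/2$, in a regime where $\hbar\gg N^{-1/2}$. Such a restriction is hard to remove, because an estimate valid for all small $\hbar$ contains the mean-field limit for classical point particles. That limit was obtained only recently: for square integrable forces in \cite{BDJ}, for the planar Coulomb force by Duerinckx and Jabin \cite{DJ}, and for all sub-Coulomb forces in three dimensions by Nam and Nguyen \cite{NN}. These three works are purely classical.

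Here we prove that the quantum mean-field limit for the planar Coulomb potential is uniform in $\hbar$. The convergence holds in trace norm, with a rate, for groups of up to $N^{0.999}$ particles. It yields the planar Vlasov--Poisson equation along every sequence $N\to\infty$, $\hbar\to0$.

Our Fock-space formulation parallels the uniformization of Belavkin and Maslov \cite{BM}. They replace a nonlinear Hamiltonian equation by linear equations in the tensor powers, summed with Poisson weights. Their construction treats classical and quantum systems alike, and it allows the linear equations to be ultrahyperbolic. We apply second quantization with Poisson weights, for which we keep their term, to the square root of the density operator. In suitable coordinates the square root satisfies a Hartree equation with an indefinite Laplacian, and $\hbar$ enters only through translations in the argument of the force. Estimates in translation invariant norms are therefore independent of $\hbar$. Since the linear evolution is unitary, it is enough to construct one sufficiently regular approximate solution. No regularity of the true $N$-particle state is needed.

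Several ingredients are borrowed. The square-root form of the Vlasov equation occurs in \cite{FKS}, and its mean-field limit for regular forces in \cite{NP}. Mixed states are purified in \cite{BJPSS,CLS}. The expansion around coherent states comes from \cite{He,RS}, norm approximation by pair excitations from \cite{GMM,LNS}, and the cancellation of a singular pair term by a quadratic transformation from \cite{BOS}. The gain that makes this cancellation possible here is a form of velocity averaging \cite{GLPS}, which is also used in \cite{DJ}.

The limitations should be stated. The initial states are tensor powers of a smooth mixed state, as in \cite{GMP}, and Bose or Fermi statistics is not imposed. The Coulomb potential in three dimensions is not reached, and at $\hbar=0$ the range of singularities in \cite{NN} is wider than ours. No attempt is made to optimize the rate.

We first state the result and pass to the square root. We then uniformize the resulting equation, construct its approximate solution, and return to the density operators. The regularity of the Hartree solution is proved in the Appendix.

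\section{Vlasov and Hartree Equations for the Square Root}

\subsection{ \ }

Let $d=2$ or $3$.

\begin{definition}
A real potential on $\R^d$ is called admissible, with index $s$, if $V=V_0+\sum_{j\ge1}V_j$, where all terms are real, even and smooth, all derivatives of $V_0$ of positive order are bounded, and
\begin{equation}\label{dy}
\operatorname{supp}V_j\subset\{|x|\le2^{-j}\},\qquad |\partial^\beta V_j|\le C_\beta\,2^{j(|\beta|+d/2-1-s)}\qquad(j\ge1).
\end{equation}
We require that either $s>0$, or $s=0$ and $d=2$.
\end{definition}

The planar Coulomb potentials $\pm\log|x|$ are admissible with $s=0$. The potentials $\pm|x|^{-\lambda}$ in $\R^3$, $0<\lambda<1/2$, are admissible with $s=1/2-\lambda$. Both facts are checked in the Appendix. Write $V^{J}=\sum_{0\le j\le J}V_j$. From \eqref{dy} and interpolation,
\begin{equation}\label{dy2}
\|V_j\|_{H^\sigma}\lesssim2^{j(\sigma-1-s)}\quad(\sigma\ge0),\qquad\|\nabla V_j\|_{L^1}\lesssim2^{-j}.
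\end{equation}

The Hamiltonian of the particles is
\[
H_N=-\frac{\hbar^2}2\sum_{i=1}^N\Delta_i+\frac1N\sum_{i<l}V(q_i-q_l),
\]
and $H_N^J$ denotes the same operator with $V^J$ in place of $V$. The singular part of $V$ is in $L^2$, and $V_0$ grows at most linearly. All these operators are therefore essentially self-adjoint on $C_c^\infty$ \cite{FL}. Since $H_N^J\to H_N$ on this common core, the unitary groups converge strongly as $J\to\infty$, for fixed $N$ and $\hbar$.

Let $g(t,x,v)$ be a real smooth solution, compactly supported in $(x,v)$, of
\begin{equation}\label{vl}
\partial_tg+v\cdot\nabla_xg-(\nabla V*\nu)\cdot\nabla_vg=0,\qquad\nu=\int g^2\dd v,\qquad\int g^2\dd x\dd v=1,
\end{equation}
on a compact interval $I$ that contains $[0,t_*]$ in its interior. Then $f=g^2$ solves the Vlasov equation. For the planar Coulomb potential, such a solution exists on every interval for every normalized real $g(0)\in C_c^\infty$ (see \cite{UO} and the Appendix).

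With $\operatorname{Op}$ the Weyl quantization, put
\[
\rho_0=(2\pi\hbar)^d\operatorname{Op}(g(0))^2,\qquad\rho_N(t)=\ee^{-\ii tH_N/\hbar}\rho_0^{\otimes N}\ee^{\ii tH_N/\hbar}.
\]
The operator $\rho_0$ is positive and has trace one. Let $\rho_N^{(k)}$ be the $k$-particle marginal of $\rho_N$. Let $\rho(t)$ be the solution with initial value $\rho_0$ of the Hartree equation
\begin{equation}\label{ha}
\ii\hbar\,\partial_t\rho=\Big[-\frac{\hbar^2}2\Delta+V*\nu_\rho,\rho\Big],\qquad\nu_\rho(q)=\rho(q,q).
\end{equation}
The potential $V*\nu_\rho$ matters only up to a constant. Our result is the following.

\begin{proposition}\label{main}
Let $V$ be admissible. Put $\gamma=10^{-4}$ if $s=0$, and $\gamma=\min(10^{-4},s/50)$ if $s>0$. There are $\hbar_0>0$ and $C$, depending only on $V$, $g$ and $t_*$, such that
\begin{equation}\label{res}
\big\|\rho_N^{(k)}(t)-\rho(t)^{\otimes k}\big\|_{\mathrm{tr}}\le CN^{-\gamma}
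\end{equation}
for all $N$, all $0<\hbar\le\hbar_0$, all $0\le t\le t_*$ and all $k\le N^{1-3\gamma}$. Moreover, for fixed $k$ and $F\in C_c^\infty(\R^{2dk})$,
\begin{equation}\label{res2}
\Big|\operatorname{Tr}\big(\rho_N^{(k)}(t)\operatorname{Op}(F)\big)-\int F\,f(t)^{\otimes k}\Big|\le C_F\,(N^{-\gamma}+\hbar).
\end{equation}
\end{proposition}

The proof is completed in Section 5. Throughout, $N$ may be assumed large. Constants implied by $\lesssim$ do not depend on $N$, $\hbar$, $t$ or the cutoffs.

\subsection{ \ }

To a Hilbert--Schmidt operator $A$ on $L^2(\R^d)$ we assign the function
\begin{equation}\label{id}
\varphi(z)=\hbar^{d/2}A(x+\hbar y/2,\,x-\hbar y/2),\qquad z=(x,y).
\end{equation}
This is a unitary map onto $\mathfrak h=L^2(\R^{2d})$, and we use it also for $N$ particles. The commutator with $-\hbar^2\Delta/2$, divided by $\hbar$, becomes the ultrahyperbolic operator $T=-\nabla_x\cdot\nabla_y$. The commutator with a potential $u$, divided by $\hbar$, becomes multiplication by
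\begin{equation}\label{W}
W_u(x,y)=\frac{u(x+\hbar y/2)-u(x-\hbar y/2)}\hbar=\int_{-1/2}^{1/2}y\cdot\nabla u(x+\theta\hbar y)\dd\theta .
\end{equation}
The last expression also makes sense for $\hbar=0$. If $u$ is even, so is $W_u$. For every translation invariant norm $Y$ on functions of $x$, Minkowski's inequality gives
\begin{equation}\label{key}
\|W_u(\cdot,y)\|_Y\le|y|\,\|\nabla u\|_Y .
\end{equation}

We consider the equation
\begin{equation}\label{sq}
\ii\partial_t\varphi=h\varphi,\qquad h=T+U,\qquad U=W_V*|\varphi|^2,
\end{equation}
with convolution in $\R^{2d}$. It preserves the norm and the symmetry $\varphi(x,-y)=\overline{\varphi(x,y)}$, which says that $A$ is self-adjoint. Under this symmetry $U=W_{V*\nu_\rho}$ with $\rho=A^2$, so that $\rho$ solves \eqref{ha}. For $\hbar=0$, equation \eqref{sq} is solved by
\[
\varphi^0(t,x,y)=(2\pi)^{-d/2}\int\ee^{\ii v\cdot y}g(t,x,v)\dd v .
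\]
For $\hbar>0$, the function $\varphi^0(0)$ corresponds to $A=(2\pi\hbar)^{d/2}\operatorname{Op}(g(0))$, whose square is $\rho_0$.

\subsection{ \ }

Let $p=-\ii\nabla_x$. The components of $Z=(y,p)$ commute, and we define the space $X^m$ by the norm
\[
\|\varphi\|_m^2=\sum_{|\beta|\le m}\|Z^\beta\varphi\|^2 .
\]
After Fourier transformation in $x$ the free flow is a shear,
\begin{equation}\label{shear}
(\ee^{-\ii tT}\varphi)^\wedge(p,y)=\hat\varphi(p,y-tp),
\end{equation}
so it preserves every $X^m$. Equations containing $T$ are understood in the integral form obtained by conjugation with this flow.

\begin{proposition}\label{reg}
There is $\hbar_0>0$ such that, for $0<\hbar\le\hbar_0$, equation \eqref{sq} with $\varphi(0)=\varphi^0(0)$ has a unique solution in $C(I;X^{10})$. It satisfies
\[
\|\varphi(t)-\varphi^0(t)\|_{10}\lesssim\hbar,\qquad|\partial_x^\beta U|\lesssim\jb y\quad(|\beta|\le3).
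\]
\end{proposition}

The proof is given in the Appendix. From now on $\varphi$ denotes this solution, and the bound $\|\varphi\|_{10}\lesssim1$ is used without further mention.

\section{Uniformization and the Fluctuation Equation}

\subsection{ \ }

We fix the parameters
\begin{equation}\label{par}
\eta=\tfrac1{40},\qquad n=\lceil N^\gamma\rceil,\qquad L=2^J\asymp N^{1/20},\qquad\Lambda=2^{J'}\ge N^4,
\end{equation}
with integers $J,J'$. If $s=0$ we take $\Lambda\asymp N^4$. If $s>0$, then $\Lambda\ge N^4$ is arbitrary. Put $W=W_{V^{J'}}$.

The uniformization of \eqref{sq}, with this potential and the constant $1/N$, is the operator
\[
\mathbf H=\dG(T)+\frac1{2N}\int W(z-z')\,a_z^*a_{z'}^*a_{z'}a_z\dd z\dd z'
\]
in the symmetric Fock space over $\mathfrak h$. Let $\cN$ be the number operator, $\Omega$ the vacuum, and $P_N$ the projection onto the $N$-particle sector. Under \eqref{id}, the restriction of $\mathbf H$ to this sector is $A\mapsto\hbar^{-1}[H_N^{J'},A]$. Its group preserves the Schwartz space, and Duhamel's formula for the solutions used below follows by pairing with Schwartz solutions.

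The Poisson weights are introduced by the Weyl operator
\[
\cW_t=\exp\big(\sqrt N\,(a^*(\varphi(t))-a(\varphi(t)))\big),\qquad\cW_t^*a_z\cW_t=a_z+\sqrt N\varphi(t,z).
\]
For a symmetric kernel $k$ write $\mathbf a^*(k)=\frac12\int k(z,z')a_z^*a_{z'}^*$, let $\mathbf a(k)$ be its adjoint, and put $P(k)=\mathbf a^*(k)+\mathbf a(k)$. On vectors with at most $m$ particles, the operators $\mathbf a^*(k)$ and $\mathbf a(k)$ have norm at most $(m+2)\|k\|_{L^2}$. For an even potential $u$ define
\begin{gather*}
K_u(z,z')=\varphi(z)W_u(z-z')\overline{\varphi(z')},\qquad S_u(z,z')=W_u(z-z')\varphi(z)\varphi(z'),\\
Q_u=\dG(K_u)+P(S_u).
\end{gather*}
The superscripts $<$ and $>$ refer to $u=V^J$ and $u=V^{J'}-V^J$ respectively.

Substituting the shift of $a_z$ into $\mathbf H$ and using \eqref{sq}, we obtain, with a suitable real phase $\omega(t)$,
\begin{equation}\label{fl}
(\ii\partial_t-\mathbf H)\,\ee^{\ii\omega}\cW_t\chi=\ee^{\ii\omega}\cW_t\big(\ii\partial_t-\dG(h)-Q^<-Q^>-\mathcal R\big)\chi .
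\end{equation}
Here $\omega(0)=0$, and with $\delta=(W-W_V)*|\varphi|^2$,
\begin{align*}
\mathcal R&=N^{-1/2}\mathcal L_3+N^{-1}\mathcal L_4+\dG(\delta)+\sqrt N\big(a^*(\delta\varphi)+a(\delta\varphi)\big),\\
\mathcal L_3&=\int W(z-z')\,a_z^*\big(\varphi(z')a_{z'}^*+\overline{\varphi(z')}a_{z'}\big)a_z\dd z\dd z',\\
\mathcal L_4&=\frac12\int W(z-z')\,a_z^*a_{z'}^*a_{z'}a_z\dd z\dd z' .
\end{align*}

\subsection{ \ }

Put $\sigma=1+\eta$ if $s=0$, and $\sigma=2$ if $s>0$. In both cases $d/2<\sigma\le2$. Define
\[
w=\jb y\jb p^\sigma,\qquad G=\sum_{|\beta|\le3}Z^{2\beta},\qquad\tn\chi=\|\dG(w^2)^{1/2}\chi\|.
\]
Then $w^2\lesssim G$. A subscript on $w$, $G$, $y$ or $p$ indicates the particle concerned.

Let $|u|_l$ be the norm of $\nabla u$ in $H^l+W^{l,\infty}$. If $s=0$, then $\sum_{j=1}^{J'}|\nabla V_j(x)|\lesssim\min(|x|^{-1},\Lambda)$, and this sum vanishes outside the unit disc. If $s>0$, the norms $\|\nabla V_j\|_{L^2}$ are summable. In both cases
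\begin{equation}\label{norms}
|V^J|_0+|V^{J'}|_0\lesssim\sqrt{\log N},\qquad|V^J|_6\lesssim L^6 .
\end{equation}

\begin{proposition}\label{coef}
For an even potential $u$ and a symmetric function $\psi$ of at least two particles,
\begin{gather}
\|W_u(z_1-z_2)\psi\|\lesssim|u|_0\|w_1\psi\|,\label{c1}\\
\|K_u\|_{L^2}+\|S_u\|_{L^2}\lesssim|u|_0,\qquad\|G_1K_u\|_{L^2}+\|G_1S_u\|_{L^2}\lesssim|u|_6,\label{c2}\\
\|K_u\|_{\mathrm{op}}\lesssim\|\nabla u\|_{L^1},\qquad\big|W_u*|\varphi|^2\big|\lesssim\jb y\|\nabla u\|_{L^1}.\label{c3}
\end{gather}
If $\chi$ has at most $n+2$ particles, then
\begin{equation}\label{c4}
\|\mathcal R\chi\|\lesssim n^2\sqrt{\log N}\,N^{-1/2}\tn\chi+N^{-1}\|\chi\| .
\end{equation}
\end{proposition}

Indeed, by \eqref{W} and Minkowski's inequality it suffices for \eqref{c1} to consider the multiplier
\[
(\jb{y_1}+\jb{y_2})\,|\nabla u(x_1-x_2+\theta\hbar(y_1-y_2))|
\]
with $\theta$ fixed. The bounded part of $\nabla u$ is estimated directly. For the square integrable part, in the term containing $\jb{y_i}$, we take the supremum of $\psi$ in $x_i$, integrate the multiplier in $x_i$, and use $H^\sigma\subset L^\infty$. This gives \eqref{c1}. The same argument in the variable $z'$ gives
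\begin{equation}\label{M}
\Big(\int|W_u(z-z')\varphi(z')|^2\dd z'\Big)^{1/2}\lesssim\jb y\,|u|_0 .
\end{equation}
Now \eqref{c2} follows from \eqref{M} and the Leibniz rule, since $\partial_x^\beta W_u=W_{\partial^\beta u}$.

For fixed $y,y'$, the kernel $K_u$ defines an operator in $x$ of norm at most
\[
|y-y'|\,\|\nabla u\|_{L^1}\|\varphi(\cdot,y)\|_\infty\|\varphi(\cdot,y')\|_\infty ,
\]
by \eqref{key} and Young's inequality. The norm of this expression in $L^2(\mathrm dy\,\mathrm dy')$ is $\lesssim\|\nabla u\|_{L^1}$. This proves the first bound in \eqref{c3}. The second follows from \eqref{key} and $\int\jb{y'}\|\varphi(\cdot,y')\|_\infty^2\dd y'\lesssim1$.

On the $m$-particle sector, $\mathcal L_3$ consists of $O(m)$ terms, each with a factor at most $\sqrt{m+1}$. Each term is bounded by \eqref{M}, using the Cauchy--Schwarz inequality in $z'$ for the annihilating part. The operator $\mathcal L_4$ consists of $m(m-1)/2$ terms bounded by \eqref{c1}. Finally $|\delta|\lesssim\jb y\Lambda^{-1}$ by \eqref{c3} and \eqref{dy2}. Together with \eqref{norms} these bounds give \eqref{c4}.

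\subsection{ \ }

We have $P_N\cW_t\Omega=c_N\varphi(t)^{\otimes N}$, where $c_N^2=\ee^{-N}N^N/N!\asymp N^{-1/2}$. The next estimate shows that fixing the number of particles loses no power of $N$. A bound of this type is used in \cite{CLSch}.

\begin{proposition}\label{sector}
For every vector $\zeta$ in the Fock space,
\[
c_N^{-1}\|P_N\cW_t\zeta\|\lesssim\|(\cN+1)^{1/2}\zeta\|.
\]
\end{proposition}

To see this, put $\xi=\cW_t\zeta$ and $\xi'=(a(\varphi)-\sqrt N)\xi=\cW_ta(\varphi)\zeta$. Then $\|\xi'\|\le\|\cN^{1/2}\zeta\|$. The $m$-particle components satisfy $\sqrt N\xi_m=a(\varphi)\xi_{m+1}-\xi'_m$, whence
\[
\|\xi_m\|\le\sqrt{(m+1)/N}\,\|\xi_{m+1}\|+N^{-1/2}\|\xi'_m\| .
\]
Iterate this $j\le\sqrt N$ times, starting from $m=N$. The products of the square roots are at most $2$, so
\[
\|\xi_N\|\le2\|\xi_{N+j}\|+2N^{-1/4}\|\xi'\| .
\]
For at least one $j$ with $0\le j\le\sqrt N$ we have $\|\xi_{N+j}\|\le N^{-1/4}\|\xi\|$, and the assertion follows.

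\section{Approximate Solutions of the Uniformized Equation}

\subsection{ \ }

We first treat the smooth part $V^J$. Let $\Pi$ be the projection onto $\cN\le n$, and define $\chi^0$ by
\begin{equation}\label{bog}
\ii\partial_t\chi^0=\big(\dG(h)+\Pi Q^<\Pi\big)\chi^0,\qquad\chi^0(0)=\Omega .
\end{equation}
The operator $\Pi Q^<\Pi$ is bounded and self-adjoint, and by \eqref{c2} it preserves the form domain of $\dG(G)$. Thus $\chi^0$ is a unit vector in this domain and has at most $n$ particles.

\begin{proposition}\label{low}
On $[0,t_*]$ we have $\|(1-\Pi)Q^<\chi^0\|\lesssim N^{-1}$ and $\tn{\chi^0}\lesssim\sqrt n\,L^3$.
\end{proposition}

Only $P(S^<)$ changes the number of particles, and it changes it by two. Hence, for every fixed $l$, expectations in $\chi^0$ satisfy
\[
\frac{\mathrm d}{\mathrm dt}\jb{(\cN+1)^l}\le C_l\|S^<\|_{L^2}\jb{(\cN+1)^l}.
\]
By \eqref{c2} and \eqref{norms}, these moments are at most $\exp(C_l'\sqrt{\log N})$. Taking $l\ge5/\gamma$, we find $\|1_{\cN>n-2}\chi^0\|\lesssim N^{-2}$. This proves the first bound.

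For the second, observe that $[T,Z^\beta]$ is a combination of monomials in $Z$ of degree $|\beta|$. Also $[U,Z^\beta]$ is a sum of $x$-derivatives of $U$ times monomials of lower degree. By Proposition \ref{reg}, $\pm\ii[h,G]\lesssim G$ in the sense of forms. Further,
\[
[\dG(G),\dG(K^<)]=\dG([G,K^<]),\qquad[\dG(G),\mathbf a^*(S^<)]=\mathbf a^*((G_1+G_2)S^<).
\]
On vectors with at most $n$ particles these operators have norm $\lesssim nL^6$, by \eqref{c2}. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\jb{\dG(G)}\lesssim\jb{\dG(G)}+nL^6,
\]
and Gronwall's lemma completes the proof.

\subsection{ \ }

In this subsection $s=0$ and $d=2$. The kernel $S^>$ is then not small, since each scale $S_j=S_{V_j}$ is only bounded in $L^2$. It becomes small after averaging along the free flow, even over a very short time.

\begin{definition}
Put $\tau_j=2^{-j(1-\eta)}$ and $T_{12}=T_1+T_2$. The pair corrector is $b=\sum_{J<j\le J'}b_j$, where
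\[
b_j(t)=-\ii\int_0^{\tau_j}\Big(1-\frac r{\tau_j}\Big)\ee^{-\ii rT_{12}}S_j(t-r)\dd r .
\]
\end{definition}

For large $N$ and $0\le t\le t_*$, the times $t-r$ lie in $I$.

\begin{proposition}\label{cor}
The corrector is symmetric and satisfies $(\ii\partial_t-h_1-h_2)b=S^>-e$, where
\[
\|e\|\lesssim L^{-\eta/2},\qquad\|\jb{y_1}b\|\lesssim L^{-1/2},\qquad\|w_1b\|\lesssim\Lambda^{3\eta}.
\]
\end{proposition}

\begin{proof}
On $\ee^{-\ii rT_{12}}S_j(t-r)$ the operator $\ii\partial_t-T_{12}$ acts as $-\ii\partial_r$. Integration by parts gives
\[
(\ii\partial_t-T_{12})b_j=S_j-e_j,\qquad e_j=\frac1{\tau_j}\int_0^{\tau_j}\ee^{-\ii rT_{12}}S_j(t-r)\dd r .
\]
Thus $e=\sum_je_j+(U_1+U_2)b$.

We next claim that
\begin{equation}\label{Sj}
\|\jb{y_1}\jb{p_1}^\kappa S_j\|\lesssim2^{j\kappa},\qquad-\tfrac12\le\kappa\le3 .
\end{equation}
Fix $y_1$ and $z_2$. Multiplication by a function in $W^{3,\infty}$ is bounded on $H^\kappa$. By \eqref{key}, the $H^\kappa$ norm of $S_j$ in $x_1$ is therefore at most a constant times
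\[
|y_1-y_2|\,\|\nabla V_j\|_{H^\kappa}\,\|\varphi(\cdot,y_1)\|_{W^{3,\infty}}\,|\varphi(z_2)| .
\]
We have $\|\nabla V_j\|_{H^\kappa}\lesssim\|V_j\|_{H^{\kappa+1}}\lesssim2^{j\kappa}$. The remaining factors, multiplied by $\jb{y_1}$, have $L^2$ norm $\lesssim\|\varphi\|_7\|\varphi\|_1$. This proves \eqref{Sj}.

By \eqref{shear}, the integrand in $e_j$ is $\hat S_j(t-r)$ evaluated at $y_i-rp_i$. Apply the Cauchy--Schwarz inequality in $r$ with the weight $\jb{y_1-rp_1}$, and use
\[
\int_0^{\tau_j}\frac{\mathrm dr}{\jb{y_1-rp_1}^2}\le\min\Big(1,\frac\pi{|p_1|}\Big)\lesssim\jb{p_1}^{-1}.
\]
Integrating in the remaining variables and using \eqref{Sj} with $\kappa=-1/2$, we get
\[
\|e_j\|^2\lesssim\tau_j^{-1}\sup_{t\in I}\|\jb{y_1}\jb{p_1}^{-1/2}S_j(t)\|^2\lesssim\tau_j^{-1}2^{-j}=2^{-j\eta}.
\]

Finally, $\jb{y_1+rp_1}\le\jb{y_1}+\tau_j|p_1|$. Hence \eqref{Sj} gives, for $0\le\kappa\le2$,
\[
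\|\jb{y_1}\jb{p_1}^\kappa b_j\|\lesssim\tau_j2^{j\kappa}(1+\tau_j2^j)\lesssim2^{j(\kappa-1+2\eta)} .
\]
Summing over $j$ with $\kappa=0$ and with $\kappa=\sigma=1+\eta$ gives the two bounds on $b$. The bound on $e$ follows from those on $e_j$ and $\jb{y_1}b$, because $|U|\lesssim\jb y$.
\end{proof}

\subsection{ \ }

For $s>0$ we put $b=0$. In both cases define
\begin{equation}\label{app}
B=\mathbf a^*(b)-\mathbf a(b),\qquad\chi=(1+B)\chi^0,\qquad\Psi(t)=c_N^{-1}\ee^{\ii\omega(t)}P_N\cW_t\chi(t).
\end{equation}

\begin{proposition}\label{appr}
On $[0,t_*]$ the $N$-particle function $\Psi$ satisfies
\begin{equation}\label{a1}
\|(\ii\partial_t-\mathbf H)\Psi\|+\|\Psi(0)-\varphi(0)^{\otimes N}\|\lesssim N^{-\gamma},\qquad\|w_1\Psi\|^2\lesssim N^{1/2}.
\end{equation}
It has at most $n+2$ particles orthogonal to $\varphi(t)$.
\end{proposition}

\begin{proof}
The vector $\chi$ has at most $n+2$ particles, and $\|B\chi^0\|\lesssim nL^{-1/2}$. Commuting an annihilation operator through $B$ gives
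\[
\tn{B\chi^0}\lesssim n\|b\|\,\tn{\chi^0}+n\|w_1b\| .
\]
By Propositions \ref{low} and \ref{cor} and the choice \eqref{par},
\begin{equation}\label{chi}
\|\chi\|\lesssim1,\qquad\tn\chi\lesssim nN^{3/10}.
\end{equation}

Let $\zeta=(\ii\partial_t-\dG(h)-Q^<-Q^>-\mathcal R)\chi$. This vector has at most $n+4$ particles. Suppose first that $s=0$. Proposition \ref{cor} and its adjoint give
\[
\ii\partial_tB-[\dG(h),B]=P(S^>-e).
\]
The term $P(S^>)\chi^0$ thus cancels, and by \eqref{bog},
\begin{align*}
\zeta={}&-(1-\Pi)Q^<\chi^0-P(e)\chi^0-\dG(K^>)\chi^0\\
&+B\Pi Q^<\chi^0-(Q^<+Q^>)B\chi^0-\mathcal R\chi .
\end{align*}
The terms of the first line are $\lesssim N^{-1}$, $nL^{-\eta/2}$ and $nL^{-1}$ respectively, by Propositions \ref{low} and \ref{cor} and by \eqref{c3}. The two terms containing $B$ are $\lesssim n^2L^{-1/2}\sqrt{\log N}$. The last term is $\lesssim n^3N^{-1/5}\sqrt{\log N}$, by \eqref{c4} and \eqref{chi}. Hence
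\[
\|\zeta\|\lesssim nN^{-1/1600}.
\]

If $s>0$, then $\zeta=-(1-\Pi)Q^<\chi^0-Q^>\chi^0-\mathcal R\chi^0$. By \eqref{c2} and \eqref{dy2}, $\|Q^>\chi^0\|\lesssim nL^{-s}$. Hence
\[
\|\zeta\|\lesssim n\big(N^{-1/1600}+N^{-s/20}\big).
\]

In both cases $\sqrt n\,\|\zeta\|\lesssim N^{-\gamma}$, by the choice of $\gamma$. Since $P_N$ commutes with $\mathbf H$, the first term in \eqref{a1} is bounded by \eqref{fl} and Proposition \ref{sector}. The same proposition, applied to $B(0)\Omega$, bounds the second term by a constant times $L^{-1/2}$.

Next, the shift of $a_z$ and \eqref{chi} give
\[
\tn{\cW_t\chi}\le\tn\chi+\sqrt N\,\|w\varphi\|\,\|\chi\|\lesssim\sqrt N .
\]
Thus $\|w_1\Psi\|^2=N^{-1}\tn\Psi^2\lesssim c_N^{-2}\lesssim N^{1/2}$.

Finally, the number of particles orthogonal to $\varphi(t)$ commutes with $\cW_t$ and $P_N$, and on $\chi$ it takes values at most $n+2$.
\end{proof}

\section{Convergence of the Density Operators}

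\subsection{ \ }

It remains to remove the cutoff $\Lambda$. For $s=0$ this cannot be done in the norm of $\Psi$ uniformly in $\hbar$, because $\nabla V\notin L^2_{\mathrm{loc}}$. It can be done for the density operator, which is quadratic in $\Psi$.

\begin{proposition}\label{cut}
Let $s=0$ and $j\ge1$. Let $A$ be the Hilbert--Schmidt operator corresponding to a symmetric $N$-particle function $\Psi$. Then
\[
\big\|\hbar^{-1}[V_j(q_1-q_2),AA^*]\big\|_{\mathrm{tr}}\lesssim2^{-j/2}\|w_1\Psi\|^2 .
\]
\end{proposition}

\begin{proof}
Put $D=\hbar^{-1}[V_j(q_1-q_2),A]$. The commutator in question equals $DA^*-AD^*$, so it suffices to estimate $DA^*$. Let $R=2^{1-j/2}$, and let $E$ be multiplication by the indicator of $|q_1-q_2|\le R$. Then
\[
\|DA^*\|_{\mathrm{tr}}\le\|D\|_{\mathrm{HS}}\|AE\|_{\mathrm{HS}}+\|D(1-E)\|_{\mathrm{HS}}\|A\|_{\mathrm{HS}}.
\]
By \eqref{c1} and \eqref{dy2}, $\|D\|_{\mathrm{HS}}\lesssim\|w_1\Psi\|$. The operator $AE$ corresponds to $\Psi$ restricted to a disc of radius $R$ in $x_1$, whose center depends on the other variables. The Sobolev inequality in $x_1$ gives $\|AE\|_{\mathrm{HS}}\lesssim R\|w_1\Psi\|$.

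Denote the arguments of the kernels by $q$ and $q'$. On the support of the kernel of $D(1-E)$ we have $|q_1'-q_2'|>R$. Therefore $V_j(q_1'-q_2')=0$, and consequently $|q_1-q_2|\le2^{-j}\le R/2$. Since
\[
\hbar(y_1-y_2)=(q_1-q_2)-(q_1'-q_2'),
\]
we have $\hbar^{-1}\le2|y_1-y_2|/R$ on this support. The function corresponding to $D(1-E)$ is thus bounded pointwise by
\[
2R^{-1}|y_1-y_2|\,\big|V_j(x_1-x_2+\hbar(y_1-y_2)/2)\big|\,|\Psi| .
\]
The argument for \eqref{c1} gives
\[
\|D(1-E)\|_{\mathrm{HS}}\lesssim R^{-1}\|V_j\|_{L^2}\|w_1\Psi\|\lesssim2^{-j/2}\|w_1\Psi\| .
\]
Combining these bounds proves the assertion.
\end{proof}

\subsection{ \ }

We can now prove Proposition \ref{main}. Let $A_N(t)$ be the operator corresponding to the function $\Psi(t)$ of \eqref{app}, and put $\tilde\rho_N=A_NA_N^*$. By \eqref{a1} and unitarity, $\|\Psi\|=1+O(N^{-\gamma})$. Again by \eqref{a1}, $\tilde\rho_N$ satisfies the von Neumann equation for $H_N^{J'}$ up to a source of trace norm $O(N^{-\gamma})$. Its initial value is within $O(N^{-\gamma})$ of $\rho_0^{\otimes N}$.

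Let $J''\ge J'$. If $s>0$ we simply take $J'=J''$, which is allowed because all the estimates are then independent of $\Lambda$. If $s=0$, replacing $H_N^{J'}$ by $H_N^{J''}$ adds a further source. By Proposition \ref{cut} and \eqref{a1}, its trace norm is
\[
\lesssim\frac1N\binom N2\sum_{j>J'}2^{-j/2}N^{1/2}\lesssim N^{3/2}\Lambda^{-1/2}\lesssim N^{-1/2}.
\]
Let $\rho_{N,J''}$ be the evolution of $\rho_0^{\otimes N}$ under $H_N^{J''}$. Unitary conjugation preserves the trace norm, so Duhamel's formula gives
\begin{equation}\label{d1}
\|\rho_{N,J''}(t)-\tilde\rho_N(t)\|_{\mathrm{tr}}\lesssim N^{-\gamma}
\end{equation}
uniformly in $J''$.

Let $\pi_k$ project each of the first $k$ particles onto $\varphi(t)$. By the last assertion of Proposition \ref{appr} and the symmetry of $\Psi$,
\[
\|(1-\pi_k)\Psi\|^2\le\frac{k(n+2)}N\|\Psi\|^2\lesssim N^{-2\gamma}\qquad(k\le N^{1-3\gamma}).
\]
The function $\pi_k\Psi$ corresponds to an operator $A(t)^{\otimes k}\otimes A'$, where $A(t)^2=\rho(t)$ and $\|A'\|_{\mathrm{HS}}=1+O(N^{-\gamma})$. The $k$-particle marginal of the associated density operator is $\|A'\|_{\mathrm{HS}}^2\,\rho(t)^{\otimes k}$. Since
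\[
\|A_1A_1^*-A_2A_2^*\|_{\mathrm{tr}}\le(\|A_1\|_{\mathrm{HS}}+\|A_2\|_{\mathrm{HS}})\|A_1-A_2\|_{\mathrm{HS}},
\]
we conclude from \eqref{d1} that
\begin{equation}\label{d2}
\|\rho_{N,J''}^{(k)}(t)-\rho(t)^{\otimes k}\|_{\mathrm{tr}}\lesssim N^{-\gamma}.
\end{equation}
For fixed $N$ and $\hbar$, strong convergence of the unitary groups implies $\rho_{N,J''}(t)\to\rho_N(t)$ in trace norm. This proves \eqref{res}.

For \eqref{res2}, note that $\operatorname{Op}(F)$ is bounded uniformly in $\hbar$. By Proposition \ref{reg}, $A(t)$ differs from $(2\pi\hbar)^{d/2}\operatorname{Op}(g(t))$ by $O(\hbar)$ in Hilbert--Schmidt norm. The Weyl product formula for the fixed smooth symbols $F$ and $g(t)^{\otimes k}$ then gives
\[
\operatorname{Tr}\big(\rho(t)^{\otimes k}\operatorname{Op}(F)\big)=\int F\,(g(t)^2)^{\otimes k}+O(\hbar).
\]
Together with \eqref{res}, this completes the proof.

\subsection{ \ }

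Since the estimate is uniform in $\hbar$, it also yields the classical limit of \cite{DJ}, for our data and the repulsive sign, in total variation and with a rate.

\begin{proposition}
Let $d=2$ and $V=-\log|x|$. Let $F_N^{(k)}(t)$ be the marginals of the classical $N$-particle system with initial law $f(0)^{\otimes N}$. Then
\[
\|F_N^{(k)}(t)-f(t)^{\otimes k}\|_{L^1}\le CN^{-\gamma}\qquad(0\le t\le t_*,\ k\le N^{1-3\gamma}).
\]
\end{proposition}

Indeed, fix $N$ and $J''$ in \eqref{d2} and let $\hbar\to0$. The $L^1$ distance between Husimi functions is at most the trace distance. The Husimi function of $\rho_{N,J''}^{(k)}$ converges weakly to the classical marginal for the smooth potential $V^{J''}$, by Egorov's theorem. That of $\rho^{\otimes k}$ converges weakly to $f^{\otimes k}$. Lower semicontinuity gives the bound for $V^{J''}$, uniformly in $J''$.

For the repulsive potential, conservation of energy excludes collisions and escape to infinity in finite time. Each trajectory starting from distinct points therefore coincides on $[0,t_*]$ with the trajectory for $V^{J''}$ once $J''$ is large. Letting $J''\to\infty$ proves the assertion.

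\section{Appendix}

We first check the examples. Let $\vartheta\ge0$ be a smooth radial function, supported in the unit ball and equal to one near zero. By scaling,
\[
-\log|x|=c+\int_0^\infty\big(\vartheta(x/r)-1_{r>1}\big)\frac{\mathrm dr}r,\qquad|x|^{-\lambda}=c_\lambda\int_0^\infty\vartheta(x/r)\frac{\mathrm dr}{r^{1+\lambda}} .
\]
Take for $V_j$ the part of the integral over $2^{-j-1}<r<2^{-j}$, and for $V_0$ the rest. Then \eqref{dy} holds with the stated indices.

The global existence of $g$ in the plane is classical \cite{UO}, and the reason is independent of the sign of $V$. If the velocities in the support of $g$ are bounded by $P$, then
\[
\|\nabla V*\nu\|_\infty\lesssim\|\nu\|_1^{1/2}\|\nu\|_\infty^{1/2}\lesssim\|g(0)\|_\infty P .
\]
The support thus grows at most exponentially. The usual continuation argument then propagates all derivatives.

We now prove Proposition \ref{reg}. Let $m=10$ and $0\le\hbar\le1$, and write $U^\hbar[\phi,\psi]=W_V*(\bar\phi\psi)$. By \eqref{W},
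\[
\partial_x^\beta U^\hbar[\phi,\psi](x,y)=\int_{-1/2}^{1/2}\!\!\int(y-y')\cdot\Big(\nabla V*\partial_x^\beta(\bar\phi\psi)(\cdot,y')\Big)\big(x+\theta\hbar(y-y')\big)\dd y'\dd\theta .
\]
We use $\nabla V\in L^1+L^\infty$, the Leibniz rule and $H^2\subset L^\infty$. The weight $\jb{y'}$ is placed on the factor with fewer derivatives. This gives
\begin{equation}\label{U}
\|\partial_x^\beta U^\hbar[\phi,\psi](\cdot,y)\|_Y\lesssim\jb y\,\|\phi\|_m\|\psi\|_m ,
\end{equation}
with $Y=L^\infty$ for $|\beta|\le m-3$, and with $Y=L^2+L^\infty$ for $|\beta|\le m$.

Let $|\alpha|\le m$. The commutator $[Z^\alpha,U^\hbar]u$ is a sum of terms $(\partial_x^\beta U^\hbar)Z^{\alpha'}u$, with $\beta\ne0$ and $|\alpha'|=|\alpha|-|\beta|$. If $|\beta|\le m-3$, we use the first form of \eqref{U} and $\|\jb yZ^{\alpha'}u\|\lesssim\|u\|_m$. Otherwise $|\alpha'|\le2$. We then use the second form, and bound $\jb yZ^{\alpha'}u$ in $L^2_y(L^2_x\cap L^\infty_x)$ by $\|u\|_5$. Consequently
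\begin{equation}\label{tame}
\begin{aligned}
\|[Z^\alpha,U^\hbar[\phi,\psi]]u\|&\lesssim\|\phi\|_m\|\psi\|_m\|u\|_m,\\
\|U^\hbar[\phi,\psi]u\|_m&\lesssim\|\phi\|_m\|\psi\|_m\|u\|_{m+1}.
\end{aligned}
\end{equation}

The potential $U^\hbar[\phi,\phi]$ is real, and $[T,Z^\alpha]$ has degree $|\alpha|$. The standard energy method therefore applies to \eqref{sq}. The iterates are bounded in $X^m$ by the first estimate in \eqref{tame}, and they contract in $X^{m-1}$ by the same estimates with $m-1$ in place of $m$. This gives a unique local solution, which continues as long as its $X^m$ norm stays bounded.

The difference $u=\varphi-\varphi^0$ vanishes at $t=0$ and satisfies
\begin{align*}
\ii\partial_tu={}&\big(T+U^\hbar[\varphi,\varphi]\big)u+\big(U^\hbar[u,\varphi]+U^\hbar[\varphi^0,u]\big)\varphi^0\\
&+\big(U^\hbar-U^0\big)[\varphi^0,\varphi^0]\,\varphi^0 .
\end{align*}
The function $\varphi^0$ is bounded on $I$ in every $X^l$. The operators $U^\hbar$ and $U^0$ differ only by the translation $\theta\hbar(y-y')$, so the last term is $O(\hbar)$ in $X^m$ by the mean value theorem. As long as $\|u\|_m\le1$, the estimates \eqref{tame} give
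\[
\Big|\frac{\mathrm d}{\mathrm dt}\|u\|_m\Big|\lesssim\|u\|_m+\hbar .
\]
For sufficiently small $\hbar_0$, the solution thus exists on all of $I$ and $\|u\|_m\lesssim\hbar$. The bound on the derivatives of $U$ is contained in \eqref{U}.

\end{document}
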